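# How few automorphisms can a finite $p$-group have?

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every prime $p$ and every $n\ge 2$, each group of order $p^n$ has at least $p^{n^{3/4}/4}$ automorphisms, and some group of order $p^n$ has at most $p^{11n^{3/4}}$. The same holds for the $p$-part of the number of automorphisms. This determines the order of growth in the Ledermann–Neumann problem for $p$-groups, where the best lower bound has had the form $p^{c\sqrt n}$ since 1956. The main tool is a new inequality: an $r$-generator subgroup of the Schur multiplier of a finite group $Q$ has order at most $|Q|^{\sqrt{24r}}$. We also disprove, for every prime, Schmid's conjecture on the cohomology of $Z(\Phi(G))$.

## 1. Introduction

A basic problem about finite $p$-groups is to decide which automorphisms they are forced to have. Gaschütz [7] proved that every nonabelian finite $p$-group has a noninner automorphism of $p$-power order. Berkovich conjectured that there is one of order $p$. Abdollahi [1] proved this when $G/Z(G)$ is powerful, and Kızmaz [13] recently proved it in general.

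This paper treats the quantitative problem. Write $|X|_p$ for the $p$-part of $|X|$, and put
$$a_p(n)=\min_{|G|=p^n}\log_p|\mathrm{Aut}(G)|,\qquad b_p(n)=\min_{|G|=p^n}\log_p|\mathrm{Aut}(G)|_p .$$

**Known lower bounds.** In 1956 Ledermann and Neumann [14] found a function $g$ such that $|G|_p\ge p^{g(h)}$ implies $|\mathrm{Aut}(G)|_p\ge p^h$ for every finite group $G$. In the same year Green [9] showed that $g$ can be taken quadratic, so that $b_p(n)\ge c\sqrt n$. Later work [10, 12, 3] improved the coefficients but not the order of growth. The best bound we know is that of Burmester and Exarchakos [3], as quoted in [6]: $b_p(n)\ge\lfloor\sqrt{7n}\rfloor$ for $n\ge252$.

**Known upper bounds.** It was long conjectured that $|G|$ divides $|\mathrm{Aut}(G)|$ for every nonabelian finite $p$-group. González-Sánchez and Jaikin-Zapirain [8] disproved this by showing that $\liminf a_p(n)/n\le 40/41$. They asked whether $|\mathrm{Aut}(G)|\ge\varphi(|G|)^\alpha$ for some absolute $\alpha>0$, where $\varphi$ is Euler's function (Kourovka Notebook, Problem 20.26). Gan, Omirov and Ruan [6] answered this negatively by proving that $\liminf a_p(n)/n=0$ for $p\ge7$.

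We improve both bounds until they agree up to an absolute constant.

**Theorem A.** *For every prime $p$ and every $n\ge2$,*
$$\tfrac14\,n^{3/4}\ \le\ b_p(n)\ \le\ a_p(n)\ \le\ 11\,n^{3/4}.$$

Equivalently, the least Ledermann–Neumann function for $p$-groups has order of growth $h^{4/3}$, uniformly in $p$. We have not tried to optimize the constants. Theorem A also gives the correct replacement, for nilpotent groups, of the inequality proposed in [8].

**Corollary.** *Every finite nilpotent group $G$ satisfies*
$$\log_2|\mathrm{Aut}(G)|\ge\tfrac14\bigl(\log_2\varphi(|G|)\bigr)^{3/4}.$$
*The exponent $3/4$ cannot be increased, even if $\frac14$ is replaced by a smaller positive constant.*

The lower bound rests on the following inequality.

**Theorem B.** *Let $Z$ be a central subgroup of a finite group $G$, and suppose that $G'\cap Z$ can be generated by $r$ elements. Then*
$$|G'\cap Z|\le|G:Z|^{\sqrt{24r}}.$$
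*Moreover, every $r$-generator subgroup of the Schur multiplier $M(Q)$ of a finite group $Q$ has order at most $|Q|^{\sqrt{24r}}$.*

Schur's theorem that $(\exp M(Q))^2$ divides $|Q|$ gives only the bound $|Q|^{r/2}$. The square root in Theorem B is optimal: if $Q=(\mathbb Z/p^e)^k$, then $M(Q)$ has rank $\binom k2$ and order $|Q|^{(k-1)/2}$.

For arbitrary finite groups, in contrast, Green's quadratic function has the right order of growth.

**Theorem C.** *For every prime $p$ and every $m\ge2$ there is a finite perfect group $G$ with $|G|_p\ge p^{m^2}$ and $|\mathrm{Aut}(G)|_p\le p^{19m+24}$.*

Our last result concerns the cohomological method for producing noninner automorphisms. Schmid [16] proved that the Tate cohomology $\hat H^i(G/\Phi(G),Z(\Phi(G)))$ is nonzero for every nonabelian regular $p$-group. He conjectured the same for nonregular groups; see [1, Conjecture 1.1]. Abdollahi [2] found counterexamples of order $2^8$ by computer. Restrictions on possible counterexamples appear in [4], but we know of no earlier counterexample for odd $p$. Write $\Phi^k(G)$ for the $k$-th term of the Frattini series, with $\Phi^1(G)=\Phi(G)$.

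**Theorem D.** *For every prime $p$ and every $k\ge1$ there is a two-generator finite $p$-group $G$ such that, for $N=\Phi^k(G)$, the center $Z(N)$ is the regular $\mathbb F_p[G/N]$-module. Consequently $\hat H^i(G/N,Z(N))=0$ for all $i$, and every automorphism of $G$ fixing $N$ elementwise is inner.*

So Schmid's conjecture fails for every prime. Also, the conclusion of [1, Theorem 2.6] for odd $p$, that some noninner automorphism fixes $\Phi(G)$ elementwise, does not extend to all nonabelian $p$-groups.

**Why the exponent is $3/4$.** Let $|\mathrm{Aut}(G)|_p=p^h$. The only part of $G$ that is hard to bound is $W=G'\cap Z(G)$. Suppose that $G$ needs $d$ generators and $W$ needs $r$. Counting central automorphisms, as in [1, Lemma 2.2], gives $dr\le h$. A standard lemma gives $\log_p|W|\le dh$, and Theorem B gives $\log_p|W|\le h\sqrt{24r}$. Finally, $\min(d,\sqrt r)\le h^{1/3}$.

Throughout, $d(X)$ is the minimal number of generators of $X$, and $\log$ means $\log_p$.

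## 2. Proof of Theorem B

The first lemma is well known (compare [5, Chapter 1]).

**Lemma 2.1.** *Let $Z$ be a central subgroup of a finite $p$-group $H$. If $H/Z$ can be generated by $s$ elements, then $|H'|\le|H:Z|^s$.*

*Proof.* Write $H=\langle x_1,\dots,x_s\rangle Z$. Since $[g,x_i]$ depends only on $gZ$, it suffices to show that every element of $H'$ has the form $[g_1,x_1]\cdots[g_s,x_s]$.

We use induction on the class $c$ of $H$, and may assume $c\ge2$. By induction, an element of $H'$ is such a product multiplied by some $w\in\gamma_c(H)$. Commutation $\gamma_{c-1}(H)\times H\to\gamma_c(H)$ is bimultiplicative, so $w=\prod_i[u_i,x_i]$ with $u_i\in\gamma_{c-1}(H)$. Each $[u_i,x_i]$ is central, and $[u_i,x_i][g_i,x_i]=[u_ig_i,x_i]$. The claim follows. ∎

We will use the following fact repeatedly. If $X\le Y$ are finite $p$-groups and $y\in Y$, then
$$y^{|Y:X|}\in X. \tag{1}$$
Indeed, $|\langle y\rangle:\langle y\rangle\cap X|$ is a power of $p$ that is at most $|Y:X|$. Normality of $X$ is not needed.

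**Lemma 2.2.** *Let $Z\le H\le K$ be finite $p$-groups with $Z$ central in $K$. Put $a=|K:H|$ and $b=|K'Z:H'Z|$. For every multiple $\ell$ of $a^2b$, the map $x\mapsto x^\ell H'$ is a homomorphism $K\to H/H'$.*

*Proof.* Let $g\in K'$. By (1), $g^b=uz$ with $u\in H'$ and $z\in Z$. Then $z=u^{-1}g^b\in K'$. The transfer $K\to H/H'$ sends the central element $z$ to $z^aH'$, and it is trivial on $K'$. Hence $z^a\in H'$, and so $g^{ab}=u^az^a\in H'$.

Now let $\lambda$ be a linear character of $H$. By the previous paragraph, $\lambda^{ab}$ is trivial on $H\cap K'$. It is therefore a character of the subgroup $HK'/K'$ of the abelian group $K/K'$, and it extends to a linear character $\mu$ of $K$. For $x\in K$ we have $x^a\in H$ by (1), and
$$\lambda(x^{a^2b})=\lambda^{ab}(x^a)=\mu(x)^a .$$
Thus $x\mapsto\lambda(x^{a^2b})$ is multiplicative on $K$ for every $\lambda$. Linear characters separate the elements of $H/H'$, so $x\mapsto x^{a^2b}H'$ is a homomorphism. Composing it with a power map of the abelian group $H/H'$ gives the result for $\ell$. ∎

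The next proposition is the key step. A map is a homomorphism as soon as it is multiplicative on each pair of elements. So we need to control only the subgroups $\langle H,x,y\rangle$, and the index $|G:H|$ may be very large. A reduction to pairs of elements also underlies Mann's bound for the exponent of $G'$ [15]. Here we make the reduction relative to a greedily chosen subgroup.

**Proposition 2.3.** *Let $Z$ be a central subgroup of index $p^q$ in a finite $p$-group $G$, and let $t>0$ be real. There is a subgroup $H$ with $Z\le H\le G$ such that*

1. *$d(H/Z)\le 6q/t$, and*
2. *$g^{\ell}\in H'$ for every $g\in G'$, where $\ell=p^{\lfloor t\rfloor}$.*

*Proof.* For $Z\le H\le G$ define
$$\psi(H)=|H:Z|^2\,|H'Z:Z| .$$
Then $\psi(Z)=1$ and $\psi(H)\le p^{3q}$ for all $H$.

Start with $H=Z$. As long as there are $x,y\in G$ with $\psi(\langle H,x,y\rangle)>p^t\psi(H)$, replace $H$ by $\langle H,x,y\rangle$. The process stops after at most $3q/t$ steps. Each step adds two generators, so the final subgroup $H$ satisfies condition 1.

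Let $x,y\in G$ and $K=\langle H,x,y\rangle$. In the notation of Lemma 2.2,
$$a^2b=\psi(K)/\psi(H)\le p^t .$$
Since $a^2b$ is a power of $p$, it divides $\ell$. By Lemma 2.2, the elements $x^\ell$, $y^\ell$ and $(xy)^\ell$ lie in $H$, and $(xy)^\ell H'=x^\ell y^\ell H'$.

As $x$ and $y$ were arbitrary, $g\mapsto g^\ell H'$ is a homomorphism from $G$ to the abelian group $H/H'$. It is trivial on $G'$, which is condition 2. ∎

**Proof of Theorem B.** First let $G$ be a $p$-group. Put $W=G'\cap Z$ and $|G:Z|=p^q$. We may assume $W\ne1$, so that $q,r\ge1$. Take $H$ and $\ell$ as in Proposition 2.3. Then $W^\ell\le H'$, and $|W:W^\ell|\le\ell^r$ because $W$ is abelian with $r$ generators. By Lemma 2.1,
$$\log|W|\le r\log\ell+\log|H'|\le rt+\frac{6q^2}{t}.$$
The choice $t=q\sqrt{6/r}$ gives $\log|W|\le q\sqrt{24r}$, as required. Only this case is needed for Theorem A.

For the remaining assertions we use three classical results of Schur [11, V.23 and V.25].

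- If $Z$ is central in $G$, then $G'\cap Z$ is a quotient of $M(G/Z)$.
- A finite $p$-group $P$ is the quotient of a finite $p$-group $\tilde P$ by a central subgroup that lies in $\tilde P'$ and is isomorphic to $M(P)$.
- If $P$ is a Sylow $p$-subgroup of $Q$, then the Sylow $p$-subgroup of $M(Q)$ embeds in $M(P)$.

Recall also that the subgroups and the quotients of a finite abelian group have the same isomorphism types.

Let $P$ be a $p$-group and $A\le M(P)$ with $d(A)\le r$. A suitable quotient $G$ of $\tilde P$ has a central subgroup $Z\le G'$ with $Z\cong A$ and $G/Z\cong P$. Hence $|A|\le|P|^{\sqrt{24r}}$. The third fact gives the assertion about $M(Q)$, on multiplying over all primes. The first fact then gives the assertion for every finite $G$. ∎

## 3. The lower bound in Theorem A

**Proposition 3.1.** *If $|G|=p^n$ with $n\ge2$, and $|\mathrm{Aut}(G)|_p=p^h$, then $h\ge1$ and*
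$$n\le 3h^{4/3}+3h .$$

*Proof.* Suppose first that $G$ is abelian. Write $G=A\times\langle c\rangle$ with $c$ of maximal order. Consider the automorphisms that fix $A$ elementwise and send $c$ to $ac^j$, where $a\in A$ and $j\equiv1\pmod p$. They form a group of order $p^{n-1}$. So $h\ge n-1\ge 1$, and the result follows.

Now let $G$ be nonabelian. Put
$$Z=Z(G),\qquad Z_0=Z\cap\Phi(G),\qquad W=Z\cap G',$$
and let $d=d(G)$, $r=d(W)\ge1$, $|G:Z|=p^q$ and $|W|=p^w$. The inner automorphisms show that
$$1\le q\le h. \tag{2}$$

For $f\in\mathrm{Hom}(G,Z_0)$, the map $x\mapsto xf(x)$ is an endomorphism inducing the identity on $G/\Phi(G)$. It is therefore surjective, hence an automorphism. The automorphisms acting trivially on $G/\Phi(G)$ form a $p$-group, so $|\mathrm{Hom}(G,Z_0)|\le p^h$. We use this twice.

First, $\mathrm{Hom}(G,Z_0)$ contains $\mathrm{Hom}(G/\Phi(G),\Omega_1(W))$, which has order $p^{dr}$. Hence
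$$dr\le h,\qquad\text{and so}\qquad |Z:Z_0|\le p^d\le p^h. \tag{3}$$

Second, $B=Z_0/W\cong Z_0G'/G'$ is a quotient of $Z_0$ and a subgroup of $G/G'$. It is therefore isomorphic to a subgroup of $Z_0$ and to a quotient of $G/G'$. Thus $\mathrm{End}(B)$ embeds in $\mathrm{Hom}(G,Z_0)$, and
$$|Z_0:W|=|B|\le|\mathrm{End}(B)|\le p^h. \tag{4}$$

It remains to bound $w$. Lemma 2.1 gives $w\le dq$, and Theorem B gives $w^2\le24rq^2$. Multiplying these and using (2) and (3), we get
$$w^3\le24\,dr\,q^3\le24h^4 .$$
So $w\le3h^{4/3}$. Since $|G|=|G:Z|\,|Z:Z_0|\,|Z_0:W|\,|W|$, the result follows from (2)–(4). ∎

In particular $n\le6h^{4/3}$. As $6^{3/4}<4$, this proves $b_p(n)\ge\frac14n^{3/4}$.

## 4. The upper bound in Theorem A

Section 3 shows what an extremal group should look like. It should have about $m$ generators and a small abelianization. Its center should have rank about $m^2$ and exponent about $p^{m^2}$.

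The examples in [8] and [6] come from Lie algebras with nontrivial center in which $\mathfrak{sl}_2$ acts on a nilpotent ideal. We keep the idea of an $\mathrm{SL}_2$-action, but work directly with finite groups. This gives estimates that are uniform in all the parameters and valid for every prime.

### 4.1. The construction

Fix integers $m\ge4$ and $e\ge3$, and let $R=\mathbb Z/p^e$. Put
$$S=\left\{\begin{pmatrix}a&b\\c&d\end{pmatrix}\in \mathrm{SL}_2(R):\ a\equiv d\equiv1,\ c\equiv0\pmod p\right\},$$
$$\sigma=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad \tau=\begin{pmatrix}1&0\\p&1\end{pmatrix}.$$
An element of $S$ is determined by its entries $a,b,c$, and $|S|=p^{3e-2}$.

**Lemma 4.1.** *We have $S=\langle\sigma,\tau\rangle$ and $|S:S'|\le p^6$.*

*Proof.* Write $D(a)=\mathrm{diag}(a,a^{-1})$. Every element of $S$ factors as
$$\begin{pmatrix}a&b\\c&d\end{pmatrix}=\begin{pmatrix}1&0\\c/a&1\end{pmatrix}D(a)\begin{pmatrix}1&b/a\\0&1\end{pmatrix},$$
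and the outer factors are powers of $\tau$ and $\sigma$. The upper left entry of $\sigma^j\tau$ is $1+jp$. Applying the factorization to this element shows that $D(1+jp)\in\langle\sigma,\tau\rangle$ for all $j$. So $S=\langle\sigma,\tau\rangle$.

Conjugation by $D(1+p)^{\pm1}$ shows that $\sigma$ and $\tau$ are each conjugate to their $(1+p)^2$-th power. Their orders modulo $S'$ therefore divide the $p$-part of $p(p+2)$, which is at most $p^3$. ∎

Let $M$ be the additive group of $2\times m$ matrices over $R$, on which $S$ acts by left multiplication. For $v\in M$, let $v_1,\dots,v_m$ be its columns. We write $v=(x;y)$ when its rows are $x,y\in R^m$. Then
$$(\sigma-1)(x;y)=(y;0),\qquad(\tau-1)(x;y)=(0;px). \tag{5}$$
Let $\varepsilon_1,\dots,\varepsilon_m$ be the standard basis of $R^m$.

For $1\le i<j\le m$ choose $e_{ij}\in\{e-2,e-1,e\}$, subject to $e_{1j}=e$ for all $j$. This freedom serves only to reach every order $p^n$. Define
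$$W=\bigoplus_{i<j}\mathbb Z/p^{e_{ij}},\qquad \beta(v,v')=\bigl(\det(v_i,v'_j)\bmod p^{e_{ij}}\bigr)_{i<j}\in W .$$
The map $\beta$ is biadditive and $S$-invariant. So $N=M\times W$ is a group under
$$(v,z)(v',z')=(v+v',\,z+z'+\beta(v,v')), \tag{6}$$
and $S$ acts on $N$ by the automorphisms $s(v,z)=(sv,z)$. Put
$$G=N\rtimes S,\qquad Q=G/W=M\rtimes S .$$
Then $G$ is a $p$-group, $W$ is central in $G$, and
$$\log|G|=(2m+3)e-2+\sum_{i<j}e_{ij}. \tag{7}$$

The commutator of $(v,z)$ and $(v',z')$ is the element $\kappa(v,v')=\beta(v,v')-\beta(v',v)$ of $W$. A direct calculation gives
$$\kappa\bigl((x;0),(x';y)\bigr)=(x_iy_j+x_jy_i)_{i<j}. \tag{8}$$

**Lemma 4.2.**

1. *$Z(G)=W$.*
2. *$|G:G'|\le p^{m+6}$.*
3. *$M$ is characteristic in $Q$.*

*Proof.* 1. Since $S$ acts faithfully on $M$, the image in $Q$ of a central element of $G$ lies in $M$. It is fixed by $\sigma$, so it has the form $(x;0)$. Moreover, the expression (8) vanishes for all $y$. Recall that $e_{1j}=e$. Taking $y=\varepsilon_1$, the component $(1,j)$ gives $x_j=0$ for $j\ge2$. Taking $y=\varepsilon_2$, the component $(1,2)$ gives $x_1=0$.

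2. Taking $x=\varepsilon_i$ and $y=\varepsilon_j$ in (8) shows that $W\le G'$. So $G/G'\cong M/[M,S]\times S/S'$. The first factor has order at most $p^m$ by (5). The second has order at most $p^6$ by Lemma 4.1.

3. We show that $M$ is the only abelian subgroup of $Q$ of order $|M|$. Let $A\le Q$ be abelian, with image $T\ne1$ in $S$. Let $j$ be the largest integer such that every element of $T$ is congruent to the identity modulo $p^j$. Then $0\le j<e$ and $|T|\le p^{3(e-j)}$.

For some $s\in T$, the matrix $s-1$ has an entry of additive order $p^{e-j}$. Hence
$$|M:C_M(s)|=|(s-1)M|\ge p^{m(e-j)}.$$
Since $A\cap M\le C_M(s)$ and $m\ge4$, we obtain
$$|A|=|T|\,|A\cap M|\le p^{(3-m)(e-j)}|M|<|M| .$$
This proves 3. ∎

### 4.2. Counting automorphisms

**Proposition 4.3.** *We have* $\log|\mathrm{Aut}(G)|\le(5m+6)e+\frac12m^3+\frac{15}2m^2$.

*Proof.* Since $W=Z(G)$, the group $\mathrm{Aut}(G)$ acts on $Q$. Let $\Gamma$ be its image in $\mathrm{Aut}(Q)$.

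An automorphism $\alpha$ acting trivially on $Q$ is determined by the homomorphism $g\mapsto g^{-1}\alpha(g)$ from $G$ to $W$. As $W$ is a sum of $\binom m2$ cyclic groups, the number of such automorphisms is at most
$$|G:G'|^{\binom m2}\le p^{(m+6)\binom m2}. \tag{9}$$

Let $\Gamma_0\le\Gamma$ be the subgroup fixing both $\sigma$ and $\tau$. Then
$$|\Gamma:\Gamma_0|\le|Q|^2\le p^{(4m+6)e}. \tag{10}$$

Let $\alpha\in\Gamma_0$. It fixes $S$ elementwise and preserves $M$. So it is determined by its restriction to $M$, which is an $R$-linear bijection commuting with the two operators in (5). Write
$$\alpha(x;y)=(Ax+By;\ Cx+Dy)$$
with $A,B,C,D\in\mathrm{End}(R^m)$. Commuting with $\sigma-1$ forces $C=0$ and $D=A$. Commuting with $\tau-1$ then forces $pB=0$. Thus $A$ is invertible, and there are at most $p^{m^2}$ choices for $B$.

Fix $k$ and put $x=A\varepsilon_k$. By (8), $\kappa((\varepsilon_k;0),(0;\varepsilon_k))=0$. Since $\alpha$ is induced by an automorphism of $G$, the map $\kappa$ also vanishes on the pair of images $(x;0)$ and $(B\varepsilon_k;x)$. By (8) again,
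$$2x_ix_j\equiv0\pmod{p^{e-2}}\qquad\text{for all }i\ne j .$$
As $A$ is invertible, some $x_i$ is a unit. Every other coordinate of $x$ is then divisible by $p^{e-3}$; this includes the case $p=2$. So there are at most $m\,p^e\,p^{3(m-1)}\le p^{e+4m}$ possibilities for $A\varepsilon_k$. It follows that
$$|\Gamma_0|\le p^{m^2}\bigl(p^{e+4m}\bigr)^m=p^{me+5m^2}. \tag{11}$$

Multiply (9), (10) and (11), and use $(m+6)\binom m2\le\frac12m^3+\frac52m^2$. ∎

### 4.3. Choice of parameters

Let $n\ge2$ and $\nu=n^{1/4}$. If $\nu\le10$, the cyclic group of order $p^n$ gives $a_p(n)<n\le10n^{3/4}$.

Suppose that $\nu>10$, and put
$$m=\lceil3\nu/2\rceil,\qquad k=\binom m2+2m+3=\frac{m^2+3m+6}2,\qquad e=\left\lceil\frac{n+2}k\right\rceil .$$
Then $m\ge16$ and $\frac32\nu\le m\le\frac85\nu$. Also $k\le m^2<3\nu^2$, so $e\ge3$.

If all $e_{ij}$ equal $e$, then (7) gives $\log|G|=ke-2$. This exceeds $n$ by an integer between $0$ and $k-1$. By lowering the $e_{ij}$ with $i\ge2$, we can decrease $\log|G|$ by any integer between $0$ and $(m-1)(m-2)$. Since $(m-1)(m-2)\ge k-1$ for $m\ge9$, we can arrange that $|G|=p^n$.

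We have $e\le(n+1)/k+1$ and $(5m+6)/k\le10/m$. Hence $(5m+6)e\le10n/m+5m+7$. For $m\ge16$ we also have
$$5m+7+\tfrac{15}2m^2\le8m^2\le\tfrac12m^3 .$$
Proposition 4.3 now gives
$$\log|\mathrm{Aut}(G)|\le\frac{10n}m+m^3\le\left(\frac{20}3+\frac{512}{125}\right)\nu^3<11\,n^{3/4}.$$
This completes the proof of Theorem A. ∎

**Proof of the Corollary.** If $|P|=p^n$ with $n\ge2$, then Theorem A gives
$$\log_2|\mathrm{Aut}(P)|\ge\tfrac14n^{3/4}\log_2p\ge\tfrac14\bigl(\log_2\varphi(|P|)\bigr)^{3/4}.$$
If $|P|=p$, then $|\mathrm{Aut}(P)|=\varphi(p)$, and $\log_2\varphi(p)$ is either $0$ or at least $1$. So the inequality holds in this case too.

For nilpotent $G$, both $\log_2|\mathrm{Aut}(G)|$ and $\log_2\varphi(|G|)$ are sums over the Sylow subgroups. The result follows because $x\mapsto x^{3/4}$ is subadditive. The upper bound in Theorem A, for any fixed $p$, shows that the exponent is optimal. ∎

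## 5. Proof of Theorem C

Inequality (3) has no analogue for perfect groups, and this is why the answer changes.

Let $S=\mathrm{SL}_3(p)$ and $V=\mathbb F_p^3$. For every prime $p$, the group $S$ is perfect, has no nontrivial normal $p$-subgroup, and is generated by the three elementary matrices in positions $(1,2)$, $(2,3)$ and $(3,1)$. The modules $V$ and $V^*$ are absolutely irreducible and not isomorphic.

Put $M=V^m\oplus(V^*)^m$. Let $W$ be the $\mathbb F_p$-space with coordinates indexed by the ordered pairs $i\ne j$ in $\{1,\dots,m\}$. Define an $S$-invariant biadditive map $\beta:M\times M\to W$ by
$$\beta\bigl((v,f),(v',f')\bigr)=\bigl(f'_j(v_i)\bigr)_{i\ne j}.$$
Form $N=M\times W$ as in (6), and let $G=N\rtimes S$ and $Q=G/W=M\rtimes S$. Then $|G|_p=p^{m^2+5m+3}$ and $|Q|\le p^{6m+8}$.

Since $W=N'$ and $[M,S]=M$, the group $G$ is perfect. Since $Z(Q)=1$, we have $Z(G)=W$. As $\mathrm{Hom}(G,W)=0$, the group $\mathrm{Aut}(G)$ acts faithfully on $Q$. It preserves $M=O_p(Q)$. The subgroup $\Gamma_0$ that fixes $S\le Q$ elementwise has index at most $|Q|^3\le p^{18m+24}$ in $\mathrm{Aut}(G)$.

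By Schur's lemma, an element of $\Gamma_0$ acts on $M=(V\otimes\mathbb F_p^m)\oplus(V^*\otimes\mathbb F_p^m)$ as $(1\otimes A)\oplus(1\otimes B)$, with $A,B\in\mathrm{GL}_m(p)$. Choose $v\in V$ and $f\in V^*$ with $f(v)=1$. Lifts of $v\otimes x$ and $f\otimes y$ commute in $N$ exactly when $x_iy_j=0$ for all $i\ne j$. For nonzero $x$ and $y$, this says that both are multiples of the same standard basis vector.

The condition holds for $x=y=\varepsilon_k$, so it holds for $x=A\varepsilon_k$ and $y=B\varepsilon_k$. Thus $A$ and $B$ are monomial matrices with the same underlying permutation. Hence $|\Gamma_0|$ divides $(p-1)^{2m}m!$, whose $p$-part is at most $p^m$. Therefore $|\mathrm{Aut}(G)|_p\le p^{19m+24}$. ∎

## 6. Proof of Theorem D

Let $F$ be the free group of rank two. Put $F_0=F$ and $F_{i+1}=F_i'F_i^p$. Let $Q=F/F_k$, a finite $p$-group, and let $x,y\in Q$ be the images of the free generators. The group $Q$ has exponent dividing $p^k$. It maps onto $(\mathbb Z/p^k)^2$, with $x$ and $y$ going to a basis. Hence $x$ and $y$ have order $p^k$, and $\langle x\rangle\cap\langle y\rangle=1$.

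Let $E=\langle a,b\rangle$ be nonabelian of order $p^3$, so that $Z(E)=\langle[a,b]\rangle$ has order $p$. In the regular wreath product $E^Q\rtimes Q$, identify $E$ with the coordinate subgroup at $1\in Q$. Define
$$G=\langle ax,\ by\rangle,\qquad N=G\cap E^Q .$$
Map $F$ onto $G$ by sending the free generators to $ax$ and $by$. The composite $F\to G\to Q$ has kernel $F_k$. So $N$ is the image of $F_k$, that is, $N=\Phi^k(G)$, and $G/N\cong Q$.

The element $(ax)^{p^k}\in N$ has coordinate $a$ at every point of $\langle x\rangle$, and is trivial elsewhere. Likewise $(by)^{p^k}\in N$ has coordinate $b$ at every point of $\langle y\rangle$, and is trivial elsewhere. These supports meet only at $1$. Therefore $N$ projects onto $E$ in the coordinate $1$. Also, the commutator of the two elements generates the copy of $Z(E)$ in that coordinate.

Since $N$ is normal in $G$ and $G$ permutes the coordinates transitively, $N$ projects onto $E$ in every coordinate and contains $Z(E)^Q$. It follows that
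$$Z(N)=Z(E)^Q\cong\mathbb F_p[Q].$$
This module is induced from the trivial subgroup, so all its Tate cohomology groups vanish. For $k=1$ the group $G$ is then nonregular by Schmid's theorem, and so it is a counterexample to his conjecture.

Finally, $Q$ acts faithfully on $Z(N)$, so $C_G(N)=Z(N)$. Suppose that $\alpha\in\mathrm{Aut}(G)$ fixes $N$ elementwise. Then $g$ and $\alpha(g)$ induce the same automorphism of $N$, so $\delta(g)=\alpha(g)g^{-1}$ lies in $Z(N)$. The map $\delta$ is a crossed homomorphism that factors through $G/N$. It is principal because $H^1(G/N,Z(N))=0$. Hence $\alpha$ is conjugation by an element of $Z(N)$. ∎
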